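\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\sa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
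\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Bubbling and asymptotics of the Hermitian-Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a bounded factor, the long-time behaviour of the Hermitian-Yang-Mills flow on every holomorphic vector bundle over a compact K\"ahler surface. Neither semistability nor local freeness of the graded object is assumed. Away from finitely many points, the logarithm of the metric is a combination of \(t\) and iterated logarithms of \(t\). Near these points, the metric is equivalent to a shrinking ADHM instanton. The coefficients come from a version of the Haiden-Katzarkov-Kontsevich-Pandit filtration in which points occur as simple objects of mass zero. This filtration can differ from the one computed modulo codimension two, and so the expected extension of Lam's theorem to singular graded objects is false in every dimension at least two. When the graded object is locally free, our proof works in all dimensions, and extends Lam's theorem to unstable bundles.
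\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Donaldson and Uhlenbeck-Yau \cite{Don85,UY86}, slope stability decides whether a holomorphic vector bundle carries a Hermite-Einstein metric. If there is no such metric, the associated heat flow diverges, and one would like algebraic geometry to predict how. Haiden-Katzarkov-Kontsevich-Pandit \cite{HKKP23,HKKP18} proposed an answer in terms of a filtration labelled by iterated logarithms, which we call the HKKP filtration. The cases proved so far are ones in which the flow does not bubble. In this paper, we solve the problem on K\"ahler surfaces, and find that the bubbles change the answer.

Let \((X,\omega)\) be a compact connected K\"ahler manifold, and \(\cE\) a holomorphic vector bundle on \(X\). For a hermitian metric \(h\) on \(\cE\), write \(K_h=i\Lambda_\omega F_h\). The \emph{Hermitian-Yang-Mills flow} is
\begin{equation}\label{eq:hym}
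h^{-1}\partial_th=-2(K_h-c),
\end{equation}
where \(c\) is the average of \(\tr K_h/\rk\cE\). Solutions exist for all time \cite{Don85}.

Refine the Harder-Narasimhan filtration of \(\cE\) to a filtration with torsion-free slope stable quotients. Let \(\gr(\cE)\) be the sum of these quotients, and \(Z\) the set where \(\gr(\cE)\) is not locally free. Lam \cite[Theorem 1.1]{Lam26a} proved that if \(\cE\) is semistable and \(Z=\emptyset\), then \(\log h(t)\) is, up to a bounded term, a sum of iterated logarithms given by the HKKP filtration of the lattice of subbundles of the same slope. For \(Z\ne\emptyset\), Lam expects the same statement to hold for the lattice of subobjects in \(\Coh(X)/\Coh^{\ge2}(X)\), the category of coherent sheaves modulo those supported in codimension two. This lattice was suggested in \cite[Section 4.1]{HKKP18}.

We use a larger lattice. For a torsion-free semistable sheaf \(\cG\), let \(L(\cG)\) be the set of isomorphism classes of morphisms
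\[q\colon\cG\to\cQ\]
such that \(\cQ\) is torsion-free, is zero or has the same slope as \(\cG\), and \(q\) is surjective outside codimension two. We write \(q\le q'\) if \(q'\) factors through \(q\), and call \(\rk\ker q\) the \emph{mass} of \(q\). If \(\gr(\cG)\) is locally free, this is the lattice of subbundles of the same slope. In general it has intervals of mass zero, because \(\cQ\) can be enlarged inside \(\cQ^{**}\). Definition \ref{def:weight} adapts the HKKP construction to such lattices, and we call the result an \emph{iterated weight filtration}.

If \(X\) is a surface, or if \(Z=\emptyset\), then \(Z\) is finite and \(\cE_0=\gr(\cE)^{**}\) is a direct sum of stable bundles. Let \(h_0\) be a direct sum of Hermite-Einstein metrics on \(\cE_0\).

\begin{theorem}\label{thm:main}
Let \(\cE\) be a holomorphic vector bundle on \(X\). Suppose that \(\dim X=2\), or that \(\gr(\cE)\) is locally free. There are a smooth isomorphism \(\cE\cong\cE_0\) over \(X\setminus Z\), and commuting parallel hermitian endomorphisms \(v_0,\dots,v_n\) of \(\cE_0\), with the following properties. Put
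\[k_0(t)=h_0\exp\bigl(tv_0+\log(t)v_1+\log\log(t)v_2+\dots+\log\cdots\log(t)v_n\bigr),\]
and let \(h(t)\) be any solution of \eqref{eq:hym}.
\begin{enumerate}[(i)]
\item On each compact subset of \(X\setminus Z\), there is a constant \(C\) such that for all large \(t\),
\[C^{-1}k_0(t)\le h(t)\le Ck_0(t).\]
\item On a fixed ball around each \(p\in Z\), the bundle \(\cE\) is the cohomology of an ADHM monad framed by \(\cE_0|_p\). Let \(H_p(t)\) be its instanton metric with framing metric \(k_0(t)|_p\). Then \(C^{-1}H_p(t)\le h(t)\le CH_p(t)\) on the whole ball, for all large \(t\).
\item On a stable summand of \(\cE_0\) with Einstein constant \(c_i\), we have \(v_0=-2(c_i-c)\). On each Harder-Narasimhan factor \(\cG\), the labelled filtration defined by \(v_1,\dots,v_n\) is obtained by applying \(q\mapsto\ker q\) to any iterated weight filtration of \(L(\cG)\).
\end{enumerate}
\end{theorem}

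As the logarithm is operator monotone, (i) gives
\[\log(h_0^{-1}h(t))=tv_0+\log(t)v_1+\dots+\log\cdots\log(t)v_n+O(1)\]
locally uniformly on \(X\setminus Z\). Lam's theorem is the case \(Z=\emptyset\), \(v_0=0\).

The intervals of mass zero affect the asymptotics far from \(Z\), already in rank two.

\begin{theorem}\label{thm:rank-two}
Let \(X\) be a compact K\"ahler surface, and let \(\cE\) be a vector bundle given by an extension
\[0\to\cL_1\to\cE\to\cL_2\otimes\cI_Y\to0,\]
where \(\cL_1,\cL_2\) are line bundles of equal degree and \(Y\ne\emptyset\) is a zero-dimensional subscheme. Let \(d\) be the least integer such that \(\mathfrak m_p^d\cO_{Y,p}=0\) for all \(p\). Then, in any smooth splitting and locally uniformly on \(X\setminus Y\),
\[h(t)\asymp\begin{pmatrix}t^{-(d+1)/2}&0\\0&t^{(d+1)/2}\end{pmatrix}.\]
\end{theorem}

In \(\Coh(X)/\Coh^{\ge2}(X)\), the lattice of this bundle is the chain \(0<\cL_1<\cE\), which predicts the exponents \(\mp1/2\). This is wrong for every \(Y\ne\emptyset\). Changing the labels does not repair the prediction.

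\begin{corollary}\label{cor:counterexample}
In every dimension at least two, there is a semistable bundle on a projective manifold with the following property. The growth of the flow is given, outside codimension two, by a filtration whose subsheaves are not those of the HKKP filtration in \(\Coh(X)/\Coh^{\ge2}(X)\).
\end{corollary}

To prove Theorem \ref{thm:main}, we encode \(\cE\) as a nilpotent representation of a quiver with one vertex for each stable summand of \(\cE_0\) and one for each point of \(Z\). The latter vertices have mass zero, and there the quiver flow becomes a constraint, namely the real ADHM equation. We find the asymptotics of this constrained flow. We then glue its instantons into a metric on \(\cE\) which solves \eqref{eq:hym} up to an error integrable over space and time. In the core of an instanton, this error is controlled by the \(L^2\)-norm of the curvature, which is topological. We therefore never need to analyse the bubble tree.

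\subsection{Prior work}

The closest results are Lam's theorem and the theorems of Haiden-Katzarkov-Kontsevich-Pandit for quivers with positive masses \cite{HKKP23} and for arbitrary bundles on curves \cite{HKKP18}. Their wider programme is described in \cite{HKKP26}. We take from \cite{HKKP23,HKKP18} the definition of the filtration, the recursion in \(\log t\), the correction by a Green's operator, and the principle that integrable errors do not affect the asymptotics. The comparison between subbundles and subrepresentations for \(Z=\emptyset\) is in \cite{Lam26a}. Our proofs do not rely on that paper. Lam has since treated the K\"ahler-Ricci flow \cite{Lam26b}, again assuming that the degeneration is smooth.

The Uhlenbeck limit of the flow was identified with \(\cE_0\) by Daskalopoulos-Wentworth \cite{DW04} on surfaces, and by Jacob \cite{Jac16} and Sibley \cite{Sib15} in general. The bubbling set was identified with \(Z\) in \cite{DW07,SW15}. These results describe the limit, whereas Theorem \ref{thm:main} gives rates. Particular Yang-Mills flows on \(\R^4\) which bubble in infinite time were constructed by Sire-Wei-Zheng \cite{SWZ22}.

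Gluing concentrated instantons goes back to Taubes \cite{Tau82}, and Buchdahl \cite{Buc95} used monads to study bubbling of stable bundles on surfaces. The lattice \(L(\cG)\) is modelled on the category generated by stable bundles of one slope and the shifted skyscraper sheaves \(\cO_p[-1]\). That category is known from the relation between Bridgeland stability and the Uhlenbeck compactification, see \cite{Taj20} and its references. The word \emph{massless} is borrowed from \cite{BPPW22}.

\subsection{Outlook}

We do not determine the asymptotics when \(\dim X\ge3\) and \(Z\ne\emptyset\). In that case \(Z\) may have positive dimension and \(\cE_0\) may be singular, and we have no substitute for the ADHM model. Corollary \ref{cor:counterexample} shows that any answer must use more than the lattice modulo codimension two. It would also be interesting to know whether singularities of the limit change the rates in \cite{Lam26b} in a similar way.

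\subsection{Organisation}

Section \ref{sec:weight} defines iterated weight filtrations, and Section \ref{sec:finite} treats the quiver flow with massless vertices. Section \ref{sec:monads} collects formulae for instantons. In Section \ref{sec:normal}, we attach a quiver representation to \(\cE\) and compute its lattice. Theorem \ref{thm:main} is proved in Section \ref{sec:flow}, and Theorem \ref{thm:rank-two} and Corollary \ref{cor:counterexample} in Section \ref{sec:examples}.

\subsection{Notation}

For functions or hermitian metrics, \(f\lesssim g\) means \(f\le Cg\) for large \(t\), and \(f\asymp g\) means \(f\lesssim g\lesssim f\). \emph{Integrable} means integrable near \(t=\infty\). We order \(\R t\oplus\R\log t\oplus\R\log\log t\oplus\cdots\) by growth. Given a filtration with labels \(w_1<\dots<w_l\) in this space, we say that it \emph{gives the growth} of \(h(t)\) if \(h(t)\asymp\bigoplus_je^{w_j(t)}h_j\), for a splitting of the filtration and fixed metrics \(h_j\) on the pieces. This condition does not depend on the splitting or on the \(h_j\), and it determines the labelled filtration.

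\section{Weight filtrations}\label{sec:weight}

In this section, we extend the construction of \cite{HKKP23} to masses which may vanish.

\subsection{Lattices}

Let \(L\) be a modular lattice of finite length. A \emph{mass} is a non-decreasing function \(m\colon L\to\R\) with \(m(0)=0\) and \(m(a\vee b)+m(a\wedge b)=m(a)+m(b)\). Filtrations \((a_\lambda)_{\lambda\in\R}\) are increasing and right continuous, and run from \(0\) to \(1\). We write \(a_{<\lambda}\) for the left limit. A filtration is \emph{paracomplemented} if each interval \([a_{\lambda-1},a_\lambda]\) is complemented.

\begin{definition}\label{def:weight}
A \emph{weight filtration} is a paracomplemented filtration which minimises the energy
\[\sum_\lambda\lambda^2\bigl(m(a_\lambda)-m(a_{<\lambda})\bigr).\]
Its \emph{derived lattice} \(L'\) consists of the families \(b_\lambda\in[a_{<\lambda},a_\lambda]\) such that each \([b_{\lambda-1},b_\lambda]\) is complemented and \(\sum_\lambda\lambda(m(b_\lambda)-m(a_{<\lambda}))=0\). The mass on \(L'\) is \(\sum_\lambda(m(b_\lambda)-m(a_{<\lambda}))\).

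\emph{Iterated weight filtrations} are defined recursively. If the minimal energy is zero, take the trivial filtration with label \(0\). Otherwise, choose a weight filtration of \(L\) and an iterated weight filtration \((b^w)\) of \(L'\), and give \(b^w_\lambda\) the label \(\lambda\log t+w(\log t)\).
\end{definition}

For strictly increasing \(m\), this is the HKKP filtration. In general the minimiser is not unique, and our results hold for every sequence of choices.

\subsection{Quiver representations}

Fix a finite quiver with masses \(m_i\ge0\) at the vertices. A vertex is \emph{massive} if \(m_i>0\), and \emph{massless} otherwise. We view a representation as a family \(x=(x_a)\) of endomorphisms of \(V=\bigoplus V_i\), indexed by the arrows. We view \(m\), and any other real function \(\theta\) on the vertices, as a central element of \(\mathfrak g=\bigoplus\End V_i\). For a subrepresentation \(U\), put \(m(U)=\tr_Um\) and \(\theta(U)=\tr_U\theta\). Let \(\dim_+V=\sum_{m_i>0}\dim V_i\).

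For a metric \(h=(h_i)\), the moment map is \(\mu(x,h)=\sum_a[x_a,x_a^*]\), with adjoints taken for \(h\). If \(\zeta\in\mathfrak g\) has real eigenvalues \(\zeta_p\) in an orthonormal basis, then
\begin{equation}\label{eq:moment}
\tr(\zeta\mu)=\langle[\zeta,x],x\rangle=\sum_{p,q}(\zeta_p-\zeta_q)|x_{pq}|^2,
\end{equation}
where \(|x_{pq}|^2\) includes the sum over the arrows.

A representation is \emph{\(\theta\)-semistable} if \(\theta(V)=0\) and \(\theta(U)\le0\) for all subrepresentations \(U\). These form an abelian category of finite length, whose simple objects are called \emph{\(\theta\)-stable}. By King's theorem \cite{Kin94}, stated for real \(\theta\) in \cite[Section 3]{HKKP18}, a \(\theta\)-stable representation has a metric with \(\mu+\theta=0\).

Let \(\soc^dV\) be the subspace killed by all paths of length \(d\). A representation is \emph{nilpotent} if \(\soc^dV=V\) for some \(d\). In that case, an interval \([U,U']\) of subrepresentations is complemented exactly when \(x_aU'\subseteq U\) for all \(a\). So a filtration is paracomplemented exactly when \(x_aV_{\le\lambda}\subseteq V_{\le\lambda-1}\) for all \(a\) and \(\lambda\).

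Given such a filtration, let \(v\) be the grading operator on \(\gr V\), and let \(\bar x\) be the maps of degree \(-1\) induced by \(x\). We regard \((\gr V,\bar x)\) as a representation of a quiver with vertices \((i,\lambda)\), of mass \(m_i\), and put \(\bar\theta=mv\). The derived lattice is then the lattice of subrepresentations \(U\) of \(\bar x\) with \(\bar\theta(U)=0\).

\begin{proposition}\label{prop:derived}
A nilpotent representation \((V,x)\) has a weight filtration. For any weight filtration, there is a decomposition
\[\gr V=\bigoplus_jS_j\otimes V'_j,\qquad \bar x=x^0+y,\qquad y=\sum_bn_b\otimes x'_b,\]
with the following properties.
\begin{enumerate}[(i)]
\item The \(S_j\) are pairwise non-isomorphic \(\bar\theta\)-stable representations, with metrics satisfying \(\mu+\bar\theta=0\), and \(x^0\) is the direct sum representation.
\item For each \(j,l\), the \(n_b\) with \(b\colon j\to l\) form an orthonormal basis of the orthogonal complement of the families \([x^0,\phi]\), where \(\phi\colon S_j\to S_l\) runs over vertex-preserving linear maps.
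\item \((V',x')\) is a nilpotent representation of the quiver with vertices \(j\), arrows \(b\) and masses \(m'_j=m(S_j)\). Its lattice of subrepresentations is identified with the derived lattice by \(U'\mapsto\bigoplus S_j\otimes U'_j\).
\item If the minimal energy is positive, then \(1\le\dim_+V'<\dim_+V\).
\end{enumerate}
In particular, the recursion in Definition \ref{def:weight} terminates for every sequence of choices.
\end{proposition}

\begin{proof}
In a basis adapted to a filtration, being paracomplemented means that the weights satisfy \(v_p\le v_q-1\) whenever \(x_{pq}\ne0\). As the basis varies, only finitely many such systems of inequalities occur, and by nilpotency one of them is solvable. Each defines a polyhedron, whose projection to the massive coordinates is closed. So the minimum of the energy \(\tr(mv^2)\) is attained.

If \(U\) is a subrepresentation of \(\bar x\), lowering the weights slightly on \(U\) preserves the inequalities. By minimality, \(\bar\theta(U)\le0\). All the weights may also be raised together, so \(\bar\theta(\gr V)=0\). Hence \(\bar x\) is \(\bar\theta\)-semistable.

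Choose a Jordan-H\"older filtration of \(\bar x\), and split it at each vertex. This gives (i), and a grading of \(V'\) by position in the filtration, for which \(y\) has negative degree. Conjugating by \(1+\phi\), with \(\phi\) of degree \(-d\), subtracts \([x^0,\phi]\) from the degree \(-d\) part of \(y\), and leaves higher degrees unchanged. Doing this for \(d=1,2,\dots\) achieves (ii), and \(x'\) is nilpotent.

For (iii), we claim that a non-zero morphism \(\phi\colon S_j\to(\gr V,\bar x)\) has the form \(\id\otimes e\) with \(e\in\soc^1V'\). The equation for \(\phi\) is \([x^0,\phi]+y\phi=0\). Let \(d\) be minimal such that the \(V'\)-components of \(\phi\) lie in \(\soc^dV'\). Modulo \(\soc^{d-1}V'\), the term \(y\phi\) vanishes, so Schur's lemma gives \(\phi\equiv\id\otimes e\) with \(e\notin\soc^{d-1}V'\). If \(d\ge2\), then
\[[x^0,\phi]+\sum_bn_b\otimes x'_be\equiv0\pmod{\soc^{d-2}V'}.\]
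By (ii), all \(x'_be\) lie in \(\soc^{d-2}V'\), which is a contradiction. This proves the claim. A non-zero subrepresentation with \(\bar\theta=0\) contains a copy of some \(S_j\), and hence some \(S_j\otimes e\). Dividing by it and using induction on \(\dim V'\) gives (iii).

Finally, if \(mv\ne0\), some \(S_j\) meets a vertex where \(\bar\theta\ne0\). As \(\bar\theta(S_j)=0\), we have \(\dim_+S_j\ge2\). This gives (iv).
\end{proof}

\section{Finite-dimensional result}\label{sec:finite}

For a path of metrics on \((V,x)\), put
\[\Err(h)=mh^{-1}\dot h+\mu(x,h)+\theta.\]
The \emph{quiver flow} is the equation \(\Err(h)=0\). We take \(\theta_i=0\) at the massless vertices, so that there the equation is the constraint \(\mu_i=0\). We call \(x\) \emph{regular} if no non-zero subrepresentation or quotient has mass zero.

Fix a reference metric on \(V\). Given a solution \(h\), define \(g_t\in\prod\mathrm{GL}(V_i)\) by \(\dot g=\frac12gh^{-1}\dot h\) and \(g_0^*g_0=h(0)\). Then \(h=g^*g\), and \(\xi=\dot gg^{-1}\) is hermitian. With \(x_t=g_txg_t^{-1}\), the flow becomes
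\begin{equation}\label{eq:gauge}
\dot x_t=[\xi,x_t],\qquad 2m\xi=-\mu(x_t)-\theta.
\end{equation}

\begin{theorem}\label{thm:finite}
Let \((V,x)\) be nilpotent and regular. Suppose there are subrepresentations \(0=V^0\subset\dots\subset V^l=V\) and numbers \(\lambda_1<\dots<\lambda_l\) such that \(\theta=-\lambda_jm\) on \(V^j/V^{j-1}\). Refine this filtration by an iterated weight filtration of each \(V^j/V^{j-1}\), adding \(\lambda_jt\) to its labels. Then the quiver flow has a solution \(h\) on \([0,\infty)\), and
\begin{enumerate}[(i)]
\item at each massive vertex, the refined filtration gives the growth of \(h\),
\item \(\xi\) is bounded, \(|x_t|^2\lesssim t^{-1}\), and \(|x_t||\dot x_t|\) is integrable.
\end{enumerate}
\end{theorem}

We first solve the constraint, then prove a comparison principle, and then construct approximate solutions.

\begin{lemma}\label{lem:massless}
Let \(x\) be regular. A metric \(h_+\) at the massive vertices has a unique extension \(h\) with \(\mu_i(x,h)=0\) at all massless vertices. This extension minimises \(|x|_h^2\), and depends smoothly on \(h_+\). Along any path, the operator norm of \(h^{-1}\dot h\) equals that of \(h_+^{-1}\dot h_+\). In particular, \(h_+\asymp k_+\) implies that the extensions satisfy \(h\asymp k\).
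\end{lemma}

\begin{proof}
Let \(\zeta\ne0\) be self-adjoint and supported at the massless vertices. Along the geodesic \(he^{s\zeta}\), we have \(|x|^2=\sum e^{s(\zeta_p-\zeta_q)}|x_{pq}|^2\). If this were bounded as \(s\to\infty\), the sums of eigenspaces \(\{\zeta<0\}\) and \(\{\zeta\le0\}\) would be subrepresentations, contradicting regularity. So, on the space of extensions, \(|x|_h^2\) is geodesically convex and proper, with positive definite Hessian. By \eqref{eq:moment}, its critical points are the solutions of the constraint. This gives existence, uniqueness and smoothness.

Along a path of such extensions, define \(\xi\) and \(x_t\) as above. Differentiating the constraint gives \(\operatorname{Re}\langle[\zeta,x_t],[\xi,x_t]\rangle=0\) for all hermitian \(\zeta\) supported at the massless vertices. Let \(M\) be the operator norm of the massive part of \(\xi\). Take \(\zeta=f(\xi)\), where \(f\) is non-decreasing and vanishes exactly on \([-M,M]\). Then
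\[\sum_{p,q}(f(\xi_p)-f(\xi_q))(\xi_p-\xi_q)|(x_t)_{pq}|^2=0.\]
All terms are non-negative, so \([\zeta,x_t]=0\). The image of \(\zeta\) is then a subrepresentation of mass zero, and so \(\zeta=0\). The last assertion follows by integrating along the geodesic from \(h_+\) to \(k_+\).
\end{proof}

For two metrics \(h,k\) on a vector space, put
\begin{equation}\label{eq:sigma}
\sigma(h,k)=\log\det(h+k)-\tfrac12\log\det h-\tfrac12\log\det k,\qquad \tau=(h+k)^{-1}h-\tfrac12.
\end{equation}
If \(k^{-1}h=e^s\), then \(\sigma=\tr\log(2\cosh(s/2))\) and \(\tau=\frac12\tanh(s/2)\). Thus \(\sigma\ge0\), and \(\sigma\) is bounded exactly when \(h\asymp k\). The endomorphism \(\tau\) is self-adjoint and bounded for both metrics, and
\begin{equation}\label{eq:sigma-dot}
\dot\sigma=\tr\tau(h^{-1}\dot h-k^{-1}\dot k).
\end{equation}

\begin{lemma}\label{lem:compare}
If \(|\Err(h)|_h\) and \(|\Err(k)|_k\) are integrable, then \(h_i\asymp k_i\) at each massive vertex.
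\end{lemma}

\begin{proof}
In a \(k\)-orthonormal eigenbasis for \(s\), formula \eqref{eq:moment} gives
\[\tr\tau(\mu(x,h)-\mu(x,k))=\sum_{p,q}(\tau_p-\tau_q)(e^{s_p-s_q}-1)|x_{pq}|^2\ge0.\]
By \eqref{eq:sigma-dot}, the derivative of \(\sum_im_i\sigma(h_i,k_i)\) is at most \(\tr\tau(\Err(h)-\Err(k))\), which is integrable.
\end{proof}

\begin{proposition}\label{prop:approx-finite}
Let \(x\) be nilpotent, not necessarily regular, and let \(\theta=0\). Given an iterated weight filtration, there is a path \(k(t)\), defined for large \(t\), such that
\begin{enumerate}[(i)]
\item \(|\Err(k)|_k\) is integrable,
\item \(|x|_k^2+|k^{-1}\dot k|_k\lesssim t^{-1}\),
\item at each massive vertex, the filtration gives the growth of \(k\).
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on \(\dim_+V\). Split the weight filtration, so that \(V=\gr V\), and \(x-\bar x\) lowers weights by at least \(1+\delta\) for some \(\delta>0\). If \(mv=0\), take \(k=k_*t^{2v}\), where \(k_*\) is a fixed metric making the grading orthogonal. Then \(mk^{-1}\dot k=0\) and \(|x|_k^2\lesssim t^{-2}\), as required.

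Otherwise, apply Proposition \ref{prop:derived}. Let \(k'(s)\) be the path given by induction for \(x'\), and let \(k_1(s)\) be its tensor product with the metrics on the \(S_j\). For now, dots are derivatives in \(s\), and norms and adjoints are taken for \(k_1\). We have \(|y|^2+|k_1^{-1}\dot k_1|\lesssim s^{-1}\). Proposition \ref{prop:derived}(ii) says that \(\sum_a[y_a,(x^0_a)^*]=0\), and so
\[\mu(\bar x,k_1)+\bar\theta=\mu(y,k_1).\]
Define the self-adjoint endomorphism
\[R=\mu(y,k_1)-m\sum_{m'_j>0}\id_{S_j}\otimes\frac{\mu_j(x',k')}{m'_j}.\]
By induction, \(mk_1^{-1}\dot k_1+\mu(\bar x,k_1)+\bar\theta-R\) is integrable. As \(R\) is bilinear in \(x'\) and its adjoint, \(|R|\lesssim s^{-1}\) and \(|\dot R|\lesssim s^{-2}\).

On vertex-preserving endomorphisms of \(\gr V\), consider
\[\Box\phi=\sum_a[x^0_a,[(x^0_a)^*,\phi]]=\sum_a[(x^0_a)^*,[x^0_a,\phi]].\]
The two expressions agree because \(\mu(x^0)=-\bar\theta\) is central. The operator \(\Box\) acts only on the factors \(\Hom(S_j,S_l)\), so it is independent of \(s\). It is self-adjoint, commutes with taking adjoints, and has kernel \(\bigoplus\id\otimes\End V'_j\). Since the \(n_b\) are orthonormal, the partial trace of \(\mu(y,k_1)\) over \(S_j\) is \(\mu_j(x',k')\). The partial trace of \(R\) is therefore zero when \(m'_j>0\), and is the integrable function \(\mu_j(x',k')\) when \(m'_j=0\). Let \(-\phi\) be the image of \(R\) under the Green's operator of \(\Box\). Then \(R+\Box\phi\) is integrable, \(|\phi|\lesssim s^{-1}\) and \(|\dot\phi|\lesssim s^{-2}\).

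For \(k_2=k_1e^\phi\), we have
\[k_2^{-1}\dot k_2=k_1^{-1}\dot k_1+O(s^{-2}),\qquad \mu(\bar x,k_2)=\mu(\bar x,k_1)+\Box\phi+O(|y||\phi|+|\phi|^2).\]
The last term is \(O(s^{-3/2})\). Hence \(R_2=mk_2^{-1}\dot k_2+\mu(\bar x,k_2)+\bar\theta\) is integrable in \(s\).

Now set \(k(t)=k_2(\log t)\,t^v\). Since \(|k_2^{-1}\dot k_2|\lesssim s^{-1}\), the metric \(k_2\) and its inverse grow at most polynomially in \(s\). So \(|\bar x|_k^2\lesssim t^{-1}\) and \(|x-\bar x|^2_k\lesssim t^{-1-\delta/2}\). Using \(\bar\theta=mv\), we get
\[\Err(k)=t^{-1}R_2(\log t)+O(t^{-1-\delta/4}).\]
This proves (i), and (ii) follows from the same bounds. For (iii), note that \(k\asymp k_1(\log t)t^v\), and that an \(S_j\) with \(m_j'=0\) meets no massive vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
By Lemma \ref{lem:massless}, the flow is a smooth ordinary differential equation for \(h_+\). From \eqref{eq:moment} and \eqref{eq:gauge},
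\begin{equation}\label{eq:energy}
\frac{d}{dt}\tr(m\xi^2)=-\tr\Bigl(\xi\,\frac{d}{dt}\mu(x_t)\Bigr)=-2|\dot x_t|^2.
\end{equation}
So the massive part of \(\xi\) is bounded, and the solution exists for all time. By Lemma \ref{lem:massless}, all of \(\xi\) is bounded.

Split the filtration \((V^j)\), and let \(k=\bigoplus e^{\lambda_jt}k^j\), where \(k^j\) is given by Proposition \ref{prop:approx-finite} for \(V^j/V^{j-1}\). The \(k^j\) and their inverses grow at most polynomially, so the off-diagonal blocks of \(x\) have exponentially small \(k\)-norm. Hence \(\Err(k)\) is integrable and \(|x|^2_k\lesssim t^{-1}\). Lemma \ref{lem:compare} gives \(h_+\asymp k_+\), which is (i). By the minimising property in Lemma \ref{lem:massless}, we get \(|x_t|^2=|x|^2_h\lesssim|x|^2_k\lesssim t^{-1}\).

By \eqref{eq:gauge}, \(\tr(m\xi^2)\) now differs from a constant by \(O(t^{-1})\). So \eqref{eq:energy} gives \(\int_T^\infty|\dot x_t|^2dt\lesssim T^{-1}\). By Cauchy-Schwarz, \(\int_T^{2T}|x_t||\dot x_t|\,dt\lesssim T^{-1/2}\), and this is summable over dyadic \(T\).
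\end{proof}

\section{Monads and instantons}\label{sec:monads}

In this section, we recall the ADHM construction \cite{ADHM78,Don84}, and compute it in a trivialisation away from the origin. We refer to \cite[Chapter 3]{DK90} for background. On \(\C^2\), let \(r=|z|\), and let \(\omega_0=\frac i2\sum dz_j\wedge d\bar z_j\). We write \(T=O_*(f)\) if \(|\nabla^jT|\le C_jr^{-j}f\) for all \(j\ge0\).

\emph{ADHM data} on vector spaces \(U,W\) are a quadruple \(\sx=(B_1,B_2,I,J)\), with \(B_j\in\End U\), \(I\colon W\to U\) and \(J\colon U\to W\), such that \([B_1,B_2]+IJ=0\). We always assume that all sufficiently long words in \(B_1,B_2\) vanish. The \emph{monad} of \(\sx\), \emph{framed} by \(W\), is the complex
\[U\otimes\cO\xrightarrow{\ \sa\ }(U\oplus U\oplus W)\otimes\cO\xrightarrow{\ \sfb\ }U\otimes\cO\]
in degrees \(-1,0,1\), where
\[\sa=(B_1-z_1,\ B_2-z_2,\ J)^{\mathsf T},\qquad \sfb=(-B_2+z_2,\ B_1-z_1,\ I).\]
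For \(z\ne0\), the endomorphism \(P=r^2-\bar z_1B_1-\bar z_2B_2\) is invertible, by nilpotency. Put
\[\ell=(\bar z_1,\bar z_2,0),\qquad \kappa=(\bar z_2,-\bar z_1,0)^{\mathsf T},\qquad \eta=\bar z_1d\bar z_2-\bar z_2d\bar z_1,\]
and define
\[\iota(w)=(0,0,w)-\kappa P^{-1}Iw,\qquad \pr(\phi)=\phi_W+JP^{-1}\ell\phi\quad\text{for }\phi=(\phi_1,\phi_2,\phi_W).\]

\begin{lemma}\label{lem:trivialise}
Over \(\C^2\setminus\{0\}\), the map \(\sa\) is injective and \(\sfb\) is surjective. The map \(\iota\) is a smooth isomorphism from the trivial bundle \(W\) to \(\ker\sfb/\im\sa\), with inverse \(\pr\). In this trivialisation, the Dolbeault operator is \(\db+\beta_\sx\), where
\begin{equation}\label{eq:beta}
\beta_\sx=-JP^{-2}I\,\eta=-\sum_{j\ge0}(j+1)\,J(\bar z_1B_1+\bar z_2B_2)^jI\,\frac{\eta}{r^{2j+4}}.
\end{equation}
\end{lemma}

\begin{proof}
We have \(\ell\sa=-P\), \(\sfb\kappa=P\) and \(\ell\kappa=0\). These give injectivity and surjectivity, as well as \(\sfb\iota=0\), \(\pr\circ\,\sa=0\) and \(\pr\circ\,\iota=\id\). The ranks agree, so \(\iota\) is an isomorphism. Finally, \(\beta_\sx=\pr\circ\,\db\iota\), and \(\ell\,\db\kappa=\eta\).
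\end{proof}

Suppose now that \(\sa(0)\) is injective, and that \(U,W\) carry metrics satisfying the \emph{real ADHM equation}
\[[B_1,B_1^*]+[B_2,B_2^*]+II^*-J^*J=0.\]
Equivalently, \(\sa^*\sa=\sfb\sfb^*\). The induced metric \(H\) on the bundle \(\ker\sfb/\im\sa\) is the \emph{instanton metric}, and the metric on \(W\) is its \emph{framing metric}. We use three standard facts:
\begin{equation}\label{eq:instanton}
\Lambda_{\omega_0}F_H=0,\qquad \int_{\C^2}|F_H|^2=8\pi^2\dim U,\qquad |F_H|\le C|(\sa^*\sa)^{-1}|.
\end{equation}
The last holds because \(F_H\) is the compression of \(d\sa\,(\sa^*\sa)^{-1}\!\wedge d\sa^*+d\sfb^*(\sa^*\sa)^{-1}\!\wedge d\sfb\) to \(\ker\sfb\cap\ker\sa^*\).

\begin{lemma}\label{lem:far}
Put \(\nu=JJ^*-I^*I\). With constants depending only on \(\dim U\) and \(\dim W\), we have on \(\{r\ge C|\sx|\}\)
\[\iota^*H=1-\frac{\nu}{r^2}+O_*\Bigl(\frac{|\sx|^3}{r^3}\Bigr),\qquad |F_H|\le\frac{C}{r^2}.\]
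\end{lemma}

\begin{proof}
We have \(\iota^*H=\iota^*\iota-(\sa^*\iota)^*(\sa^*\sa)^{-1}\sa^*\iota\). This is unchanged when \(z\) and \(\sx\) are scaled by the same positive number. It is real-analytic for \(r\) near \(1\) and \(\sx\) small. There,
\[\iota^*\iota=1+r^{-2}I^*I+O(|\sx|^3),\qquad \sa^*\iota=J^*+O(|\sx|^2),\qquad \sa^*\sa=r^2+O(|\sx|),\]
where the second formula uses \(\sa^*\kappa=\bar z_2B_1^*-\bar z_1B_2^*\). The expansion follows. The curvature bound follows from \eqref{eq:instanton}.
\end{proof}

\section{Normal forms}\label{sec:normal}

From now until the end of Section \ref{sec:flow}, \(\cE\) is as in Theorem \ref{thm:main}. Write
\[\cE_0=\bigoplus_i\cF_i\otimes V_i,\]
where the \(\cF_i\) are pairwise non-isomorphic stable bundles, with Hermite-Einstein metrics of constants \(c_i\). At each \(p\in Z\), choose holomorphic coordinates with \(\omega=\omega_0+O(|z|^2)\), and holomorphic frames of the \(\cF_i\) in which the metrics are \(1+O(|z|^2)\). This identifies \(\cE_0\) near \(p\) with \(W_p\otimes\cO\), where \(W_p=\cE_0|_p\). Let \(V_p\) be a vector space whose dimension is the length of \(\cE_0/\gr(\cE)\) at \(p\).

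We define a quiver as follows.
\begin{enumerate}[(i)]
\item The vertices are the \(i\), of mass \(m_i=\frac12\Vol(X)\rk\cF_i\), and the points \(p\in Z\), of mass zero.
\item The arrows \(a\colon i\to j\) index an \(L^2\)-orthonormal basis \(\alpha_a\) of the harmonic \((0,1)\)-forms with values in \(\Hom(\cF_i,\cF_j)\).
\item There are two loops at each \(p\), and \(\rk\cF_i\) arrows in each direction between \(i\) and \(p\).
\end{enumerate}
A representation \(x\) on \(V=\bigoplus V_i\oplus\bigoplus V_p\) defines a harmonic form \(\alpha(x)=\sum\alpha_a\otimes x_a\). It also defines quadruples \(\sx_p=(B_1,B_2,I,J)\) on \((V_p,W_p)\), whose components are the arrows at \(p\) \emph{divided by} \(\sqrt2\,\pi\). The equation \(\mu_p=0\) is the real ADHM equation. By the Dolbeault lemma, we may choose smooth sections \(\gamma_a\) of \(\Hom(\cF_i,\cF_j)\), vanishing on \(Z\), such that \(\alpha_a^\circ=\alpha_a-\db\gamma_a\) is zero near \(Z\). We define \(\alpha^\circ(x)\) and \(\gamma(x)\) in the same way as \(\alpha(x)\).

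Both \(\cE_0\) and the terms of the monads are sums of fixed bundles tensored with the vertex spaces of \(V\). A map between them, possibly form-valued, therefore has \emph{coefficients}. These are the linear maps between vertex spaces obtained by applying linear functionals to the other tensor factor, at any point. We write \(T\equiv T'\pmod M\) if all coefficients of \(T-T'\) lie in \(M\).

\begin{definition}
A \emph{presentation} on a vertex-graded space \(V\) consists of an integrable Dolbeault operator \(\db_0+\beta\) on \(\bigoplus\cF_i\otimes V_i\) over \(X\setminus Z\), and ADHM data \(\sx_p\) for \(p\in Z\), such that
\begin{enumerate}[(i)]
\item the non-unital algebra \(N\subseteq\End V\) generated by the coefficients of \(\beta\) and of the \(\sx_p\) is nilpotent,
\item \(\beta=\beta_{\sx_p}\) near \(p\), and \(\sfb(0)\) is surjective for each \(\sx_p\).
\end{enumerate}
It is \emph{normal} if the \(\sx_p\) come from a representation \(x\) whose arrows generate \(N\), and \(\beta\equiv\alpha^\circ(x)\pmod{N^2}\).
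\end{definition}

Here \(\db_0\) is the Dolbeault operator of the direct sum. By Lemma \ref{lem:trivialise}, the holomorphic bundle on \(X\setminus Z\) and the sheaves \(\ker\sfb/\im\sa\) glue to a coherent sheaf \(\Phi(V)\). Near \(p\), it has a free resolution
\begin{equation}\label{eq:resolution}
0\to V_p\otimes\cO\xrightarrow{\ \sa\ }\ker\sfb\to\Phi(V)\to0.
\end{equation}
So \(\Phi(V)\) has positive depth at \(p\), and hence is torsion-free. An \(N\)-invariant graded subquotient of \(V\) inherits a presentation, provided that its maps \(\sfb(0)\) are surjective. This is automatic for quotients, and normality is inherited. Short exact sequences of subquotients give short exact sequences of monads.

The goal of this section is to prove the following two results.

\begin{proposition}\label{prop:normal}
There is a normal presentation with \(\cE\cong\Phi(V)\). Its representation \(x\) is nilpotent and regular. The Harder-Narasimhan filtration of \(\cE\) is induced by subrepresentations \(V^j\), and its factors are the \(\Phi(V^j/V^{j-1})\).
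\end{proposition}

\begin{proposition}\label{prop:lattice}
Let \(\cG=\Phi(V)\) for a normal presentation, and suppose that all \(\cF_i\) with \(V_i\ne0\) have the same slope. Then \(U\mapsto(\cG\to\Phi(V/U))\) is an isomorphism from the lattice of subrepresentations of \(x\) to \(L(\cG)\). It preserves masses, up to the factor \(\frac12\Vol(X)\).
\end{proposition}

\subsection{Existence of normal presentations}

We need to know that a holomorphic change of framing can be absorbed into the ADHM data. The proof is the usual order-by-order argument of deformation theory, as in \cite{GM88}.

\begin{lemma}\label{lem:straighten}
Let \(\sx\) be the ADHM data at \(p\) of a presentation. Let \(u\equiv1\pmod N\) be a germ of a holomorphic automorphism of \(W_p\otimes\cO\), extended by the identity on the copies of \(V_p\). There are ADHM data \(\sx'\equiv\sx\pmod{N^2}\), and a germ of an isomorphism \(G\equiv u\pmod{N^2}\) from the monad of \(\sx\) to that of \(\sx'\). In the trivialisations of Lemma \ref{lem:trivialise}, \(G\) induces a map \(\tilde u\equiv u\pmod{N^2}\).
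\end{lemma}

\begin{proof}
Write the differential of the monad as \(\delta+\sx\), where \(\delta\) is the differential for the zero data. The complex with differential \(\delta\) is the sum of \(W_p\otimes\cO\) and the Koszul resolution of \(V_p\otimes\cO_p[-1]\). At \(p\), the first cohomology of its endomorphism complex is
\[\Ext^1(\cO_p,\cO_p)\otimes\End V_p\ \oplus\ \Hom(\cO,\cO_p)\otimes\Hom(W_p,V_p)\ \oplus\ \Ext^2(\cO_p,\cO)\otimes\Hom(V_p,W_p).\]
These summands are represented by constant \((B_1,B_2)\), \(I\) and \(J\) respectively. As \(\delta\) does not act on the vertex spaces, the same holds with coefficients in \(N^d/N^{d+1}\).

Suppose that \(D=\delta+\sy+R\) has square zero, where \(\sy\) is a constant quadruple with coefficients in \(N\), and \(R\) is holomorphic with coefficients in \(N^d\). Then
\[\sy^2+[\delta,R]\equiv0\pmod{N^{d+1}}.\]
The first term is constant and the second vanishes at \(p\), so both are zero modulo \(N^{d+1}\). Hence \(R\equiv\sy_1+[\delta,\psi]\), where the constant quadruple \(\sy_1\) and the degree zero map \(\psi\) have coefficients in \(N^d\). Conjugating by \(1+\psi\) turns \(D\) into \(\delta+\sy+\sy_1\) modulo \(N^{d+1}\).

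We start with \(D=u(\delta+\sx)u^{-1}\), \(\sy=\sx\) and \(d=2\), and repeat until \(N^d=0\). This produces \(\sx'\) and \(G\). Finally, if \(\pr'\) is the projection for \(\sx'\), then \(\pr'\circ\,u\circ\iota=u\), because \(\ell\kappa=0\). So \(\tilde u=\pr'\circ\,G\circ\iota\equiv u\pmod{N^2}\).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
Let \(\cS\subset\cE\) be the first stable subsheaf in the filtration defining \(\gr(\cE)\). Enlarge \(\cS\) to \(\cS^{**}\), one unit of length at a time, pushing out the ambient sheaf. Then divide by \(\cS^{**}\), and repeat with \(\cE/\cS\). We obtain a chain of maps of torsion-free sheaves from \(\cE\) to \(0\), passing through the quotients of \(\cE\) by the Harder-Narasimhan subsheaves. Each step \(\cG\to\cG'\) has one of the forms
\[\text{(a)}\quad0\to\cF_i\to\cG\to\cG'\to0,\qquad\qquad\text{(b)}\quad0\to\cG\to\cG'\to\cO_p\to0.\]
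Given a presentation of \(\cG'\) on \(V'\), we construct one of \(\cG\) on \(\C\oplus V'\). The new line lies at the vertex \(i\) or \(p\), is killed by all coefficients, and has the given presentation as quotient.

In case (a), near a point \(p\in Z\), lift \(\ker\sfb'\to\cG'\) to \(\cG\). This exhibits \(\cG\) as the cokernel of
\[(j,\sa')\colon V'_p\otimes\cO\to\cF_i\oplus\ker\sfb',\]
where the holomorphic map \(j\) may be altered by any map of the form \(R\sa'\). Modulo such maps, \(fz_k\equiv fB'_k\) for all \(f\colon V'_p\otimes\cO\to\cF_i\). By repeated Taylor expansion and nilpotency, we may take \(j\) constant. Then \(\cG\) is the cohomology of the monad with \(B_k=B'_k\), \(I=(0,I')\) and \(J=(j,J')\). The map \(\iota\) splits (a) smoothly on a punctured neighbourhood of \(p\). After shrinking these neighbourhoods, a partition of unity extends the splittings to \(X\setminus Z\), and this defines \(\beta\).

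In case (b), the map \(\cG'\to\cO_p\) is a linear functional on \(\ker\sfb'(0)/\im\sa'(0)\). Extend it to a functional \((-f_2,f_1,f_W)\) on \(V'_p\oplus V'_p\oplus W_p\). On \(\C\oplus V_p'\), put
\[B_k=\begin{pmatrix}0&f_k\\0&B'_k\end{pmatrix},\qquad I=\begin{pmatrix}f_W\\I'\end{pmatrix},\qquad J=\begin{pmatrix}0&J'\end{pmatrix}.\]
These are ADHM data, since the functional kills \(\im\sa'(0)\). The line \(\C\) defines a Koszul subcomplex of the monad, and the connecting map is the given surjection \(\cG'\to\cO_p\). So \(\sfb\) is surjective, and the cohomology is \(\cG\). The form \(\beta\) is unchanged.

We now have a presentation of \(\cE\), with a complete flag of \(V\) which is strictly lowered by \(N\), and whose quotients realise the chain. Among all such presentations, choose one with \(\dim N\) minimal.

By \eqref{eq:beta} and integrability, \(\beta\) is, modulo \(N^2\), zero near \(Z\) and \(\db_0\)-closed. So
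\[\beta\equiv\sum_a\alpha_a^\circ\otimes x_a+\db_0\phi\pmod{N^2},\]
where \(\phi\) is smooth on \(X\), and the \(x_a\) and the coefficients of \(\phi\) lie in a vertex-graded complement of \(N^2\) in \(N\). Then \(u=1+\phi\) is holomorphic near \(Z\). Apply Lemma \ref{lem:straighten} at each \(p\), and conjugate \(\db_0+\beta\) by the unipotent automorphism \(u+\sum_p\chi_p(\tilde u-u)\). Here \(\chi_p\) is a cut-off function with small support, equal to \(1\) near \(p\). The result is a presentation \((\beta',\sx'_p)\) of the same chain, with coefficients in \(N\), and
\[\beta'\equiv\sum_a\alpha_a^\circ\otimes x_a\pmod{N^2}.\]
By minimality, its coefficients generate \(N\). So the \(x_a\) and the coefficients of the \(\sx'_p\) span \(N/N^2\). As \(N\) is nilpotent, they generate \(N\), and the new presentation is normal.

Let \(V^j\) be the term of the flag such that \(\Phi(V/V^j)\) is the quotient of \(\cE\) by its \(j\)-th Harder-Narasimhan subsheaf. The map \(\Phi(V/V^{j-1})\to\Phi(V/V^j)\) is surjective. By the long exact sequence, \(V^j/V^{j-1}\) has surjective maps \(\sfb\), and presents the \(j\)-th factor.

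Finally, \(\cE\) is locally free, so \(\sa(0)\) is injective by \eqref{eq:resolution}. By nilpotency, a non-zero subrepresentation of mass zero would meet some \(\ker\sa(0)\). Likewise, a non-zero quotient of mass zero would contradict the surjectivity of some \(\sfb(0)\). So \(x\) is regular.
\end{proof}

\subsection{The lattice of subrepresentations}

We work under the hypotheses of Proposition \ref{prop:lattice}.

\begin{lemma}\label{lem:socle}
Every non-zero morphism \(\phi\colon\cF_i\to\cG\) is \(\id\otimes e\) for some \(e\in V_i\cap\soc^1V\).
\end{lemma}

\begin{proof}
On \(X\setminus Z\), we have \(\db_0\phi+\beta\phi=0\). Near each \(p\), choose a holomorphic lift \((\phi_1,\phi_2,\phi_W)\) of \(\phi\) to \(\ker\sfb\). Let \(d\) be minimal such that, for some choice of lifts, the \(V\)-components of \(\phi\) and of the lifts lie in \(\soc^dV\).

Modulo \(\soc^{d-1}V\), the map \(\phi\) is \(\db_0\)-holomorphic. By Hartogs' theorem and stability, \(\phi\equiv\id\otimes e\). Also \(z_2\phi_1-z_1\phi_2\equiv0\). By exactness of the Koszul complex, we can alter the lift by a section of \(\im\sa\), staying in \(\soc^dV\), so that \(\phi_1,\phi_2\) take values in \(\soc^{d-1}V\). The formula for \(\pr\) then shows that \(\phi-\phi_W\) takes values in \(N\soc^{d-1}V\). By minimality of \(d\), we have \(e\notin\soc^{d-1}V\). If \(d=1\), we are done.

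Suppose \(d\ge2\), and work modulo \(\soc^{d-2}V\). Then \(\phi\equiv\phi_W\) extends smoothly over \(Z\). By normality,
\[\db_0\phi+\sum_a\alpha_a^\circ\otimes x_ae\equiv0\]
on \(X\). The classes of the \(\alpha_a^\circ\) are linearly independent, so \(x_ae\equiv0\) for all arrows between massive vertices. Evaluating \(\sfb(\phi_1,\phi_2,\phi_W)=0\) at \(p\) gives \(I(\id\otimes e)\equiv0\). So every arrow maps \(e\) into \(\soc^{d-2}V\), which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lattice}]
Outside \(Z\), each \(\Phi(V/U)\) is a quotient of \(\cG\), and an iterated extension of the \(\cF_i\). So the map is well defined. It preserves the order, and scales masses as stated.

To prove surjectivity, let \(q\colon\cG\to\cQ\) be an element of \(L(\cG)\) which is not an isomorphism. By induction on \(\dim V\), it suffices to factor \(q\) through \(\Phi(V/U)\) for some \(U\ne0\).

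Suppose first that \(\cG^{**}/\cG\to\cQ^{**}/\cQ\) is not injective. Then \(X\) is a surface, and for some \(p\in Z\), the map \(q\) kills a non-zero element \(e\) of
\[\Hom(\cO_p,\cG^{**}/\cG)=\Ext^1(\cO_p,\cG)=\ker\sa(0).\]
The second identification comes from \eqref{eq:resolution}, and is natural in \(V\). The line \(U=\C e\) is a subrepresentation, and gives an extension \(0\to\cG\to\Phi(V/U)\to\cO_p\to0\). Its class lies in the kernel of \(\Ext^1(\cO_p,\cG)\to\Ext^1(\cO_p,\Phi(V/U))\), which is \(U\). So \(q\) kills this class, and extends to \(\Phi(V/U)\).

Suppose instead that \(\cG^{**}/\cG\to\cQ^{**}/\cQ\) is injective. By the snake lemma, \(\ker q=\ker q^{**}\), so \(\ker q\) is reflexive. If it were zero, then \(q^{**}\), and hence \(q\), would be an isomorphism. So \(\ker q\) contains a reflexive stable subsheaf of the same slope. By Hartogs' theorem, this subsheaf has a non-zero map to some \(\cF_i\), and is therefore isomorphic to \(\cF_i\). By Lemma \ref{lem:socle}, it is \(\Phi(U)\) for a one-dimensional subrepresentation \(U\). Hence \(q\) factors through \(\Phi(V/U)\).

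It remains to show that if \(\cG\to\Phi(V/U')\) factors through a map \(f\colon\Phi(V/U)\to\Phi(V/U')\), then \(U\subseteq U'\). Consider the exact sequence
\[0\to\Phi(V/(U\cap U'))\to\Phi(V/U)\oplus\Phi(V/U')\to\Phi(V/(U+U'))\to0.\]
The first term and the graph of \(f\) are saturated subsheaves of the middle term, and they agree outside \(Z\). So they are equal, and \(\Phi(V/(U\cap U'))\to\Phi(V/U)\) is an isomorphism. Therefore \(U/(U\cap U')\) has mass zero and surjective maps \(\sfb(0)\). By nilpotency, it is zero.
\end{proof}

\section{Yang-Mills flow}\label{sec:flow}

In this section, we prove Theorem \ref{thm:main}. Fix a presentation as in Proposition \ref{prop:normal}. It identifies \(\cE\) with \((\cE_0,\db_0+\beta)\) over \(X\setminus Z\). Choose a reference metric on \(V\) inducing \(h_0\), and put
\[\theta_i=2(c_i-c)m_i,\qquad\theta_p=0.\]
The numbers \(-2(c_i-c)\) increase along the Harder-Narasimhan filtration, so Theorem \ref{thm:finite} applies. We obtain \(g_t\), \(x_t\) and \(\xi\) as in \eqref{eq:gauge}.

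The element \(g_t\) acts on \(\cE_0\) as a parallel automorphism, and maps the monads of \(x\) to those of \(x_t\). The latter satisfy the real ADHM equation. Let \(k^{\rm in}(t)\) be the pullback of their instanton metrics to \(\cE\), defined on fixed balls around the points of \(Z\). For a family of metrics on \(\cE\), we now write
\[\Err(k)=k^{-1}\partial_tk+2(K_k-c).\]

\begin{proposition}\label{prop:glue}
For large \(t\), there is a smooth family \(k(t)\) of smooth metrics on \(\cE\) such that
\begin{enumerate}[(i)]
\item \(\int_X|\Err(k)|_k\lesssim t^{-9/8}+|x_t||\dot x_t|\),
\item on each compact subset of \(X\setminus Z\), we have \(k\asymp g_t^*g_t\), and \(|K_k|_k\) is bounded.
\end{enumerate}
\end{proposition}

We prove this in the next two subsections, and then compare \(k\) with the flow. Let \(r\) be a smooth positive function on \(X\setminus Z\), equal to \(|z|\) near \(Z\). If \(Z=\emptyset\), take \(r=1\), and ignore everything concerning the points \(p\). Put
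\[\eps=t^{-1/2},\qquad\rho=\eps^{3/4},\]
so that \(|x_t|+|\dot x_t|\lesssim\eps\) by Theorem \ref{thm:finite}.

\subsection{The second order correction}

By normality, \(\beta-\alpha^\circ(x)-\sum\chi_p\beta_{\sx_p}\) is a finite sum of fixed smooth forms on \(X\), each tensored with a path of length at least two in the arrows of \(x\). So \(g_t\beta g_t^{-1}\) is given by the same expression in \(x_t\) as \(\beta\) is in \(x\).

To make the linear term harmonic, put \(u(x)=1-\gamma(x)\). This is unipotent, and \(g_tu(x)=u(x_t)g_t\). Conjugating \(\db_0+\beta\) by \(g_tu(x)\) gives a fixed polynomial in \(x_t\). By \eqref{eq:beta}, its part of degree \(j\) is \(O_*(\eps^jr^{-j-1})\). On \(\{r\ge\rho\}\), it therefore has the form
\begin{equation}\label{eq:expansion}
\db_0+\alpha(x_t)+\beta_2(x_t)+O_*(\eps^3r^{-4}).
\end{equation}
Here \(\beta_2\) is a quadratic map on the space of all representations on \(V\), and \(\beta_2+JI\eta/r^4\) is smooth near \(p\).

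For the metric \(h_0\) and a Dolbeault operator \(\db_0+\psi\), the K\"ahler identities give
\begin{equation}\label{eq:curvature}
K=K_{h_0}-\db_0^*\psi-(\db_0^*\psi)^*-i\Lambda_\omega(\psi\wedge\psi^*+\psi^*\wedge\psi),
\end{equation}
where \(K_{h_0}=\bigoplus c_i\id\). For \eqref{eq:expansion}, the term linear in \(x_t\) vanishes, and the quadratic term is
\[K_2=-\db_0^*\beta_2-(\db_0^*\beta_2)^*-i\Lambda_\omega(\alpha\wedge\alpha^*+\alpha^*\wedge\alpha).\]
For a representation \(y\) on \(V\), let \(\nu_p(y)=JJ^*-I^*I\in\End W_p\), and define a parallel endomorphism of \(\cE_0\) by
\[\zeta(y)=\bigoplus_i\id_{\cF_i}\otimes\frac{\mu_i(y)}{2m_i}.\]

\begin{lemma}\label{lem:correction}
There is a real quadratic map \(y\mapsto s(y)\), with values in hermitian endomorphisms of \(\cE_0\) over \(X\setminus Z\), such that
\[\tfrac12\nabla^*\nabla s+K_2=\zeta,\qquad\text{and}\qquad s=-\frac{\nu_p}{r^2}+O_*\Bigl(\frac{|y|^2}{r}\Bigr)\ \text{ near }p.\]
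\end{lemma}

\begin{proof}
Let \(s_0\) be the \(h_0\)-hermitian part of \(-\sum_p\chi_p\nu_p/r^2\). On \(X\setminus Z\), put
\[f=\zeta-K_2-\tfrac12\nabla^*\nabla s_0.\]
For the flat metric on \(\C^2\setminus\{0\}\), the function \(r^{-2}\) is harmonic, and \(\db^*(\eta/r^4)=0\). By our choice of coordinates and frames, the terms of order \(r^{-4}\) in \(f\) therefore vanish, and \(f=O_*(|y|^2r^{-3})\). In particular, \(f\in L^1\).

We claim that \(f\) is orthogonal to the parallel endomorphisms. By stability, these are the \(e=\bigoplus\id\otimes e_i\), and we may take \(e\) hermitian. First, \(\int_X\tr(e\zeta)=\sum_i\tr(e_i\mu_i)\), by the choice of \(m_i\). Next, we integrate by parts outside small spheres around \(Z\). The form \(\eta\) vanishes on the radial vector field, so \(\db_0^*\beta_2\) contributes no boundary term in the limit. Hence
\[\int_X\tr(eK_2)=\langle[e,\alpha],\alpha\rangle_{L^2}=\sum_{a\colon i\to j}\tr(e[y_a,y_a^*]),\]
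where the sum is over the arrows between massive vertices. Since the unit \(3\)-sphere has volume \(2\pi^2\),
\[\int_{X\setminus Z}\tr\bigl(e\,\tfrac12\nabla^*\nabla s_0\bigr)=2\pi^2\sum_p\tr(e\nu_p).\]
By our normalisation of \(I\) and \(J\), this is the contribution of the remaining arrows to \(\sum_i\tr(e_i\mu_i)\). The claim follows.

We may thus solve \(\frac12\nabla^*\nabla s_1=f\) using the Green's operator. If \(Z\ne\emptyset\), its kernel is bounded by a multiple of the inverse square of the distance, which gives \(|s_1|\le C|y|^2/r\). Interior elliptic estimates on balls of radius comparable to \(r\) give \(s_1=O_*(|y|^2/r)\). Take \(s=s_0+s_1\).
\end{proof}

The pole of \(s\) is the one in Lemma \ref{lem:far}. It is through this pole that a bubble affects the flow on the rest of \(X\).

\subsection{Gluing}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
On \(\{r\ge\rho\}\), put \(s=s(x_t)\), and
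\[G=e^{s/2}g_tu(x)=e^{s/2}u(x_t)g_t,\qquad k^{\rm out}=G^*G.\]
Let \(\chi\) be a cut-off function equal to \(1\) on \([0,1]\) and to \(0\) on \([2,\infty)\). Define
\[k=\chi(r/\rho)\,k^{\rm in}+(1-\chi(r/\rho))\,k^{\rm out}.\]
We estimate the error in three regions.

\emph{The region \(r\ge2\rho\).} We have \(s=O_*(\eps^2r^{-2})\). By \eqref{eq:expansion}, \(G\) conjugates the Dolbeault operator of \(\cE\) to
\[\db_0+\alpha(x_t)+\beta_2(x_t)-\tfrac12\db_0s+O_*(\eps^3r^{-4}).\]
As \(s\) is hermitian, \(\db_0^*\db_0s+(\db_0^*\db_0s)^*=\nabla^*\nabla s\). So \eqref{eq:curvature} and Lemma \ref{lem:correction} give
\[GK_kG^{-1}=K_{h_0}+\zeta(x_t)+O(\eps^3r^{-5}).\]
This proves (ii), since \(e^{s/2}u(x_t)\to1\) on compact subsets of \(X\setminus Z\). Next,
\[\dot GG^{-1}=\xi+\tfrac12[s,\xi]+O(|\dot s|+|s|^2),\]
and \([s,\xi]\) is skew-hermitian. Hence
\[Gk^{-1}\dot kG^{-1}=\dot GG^{-1}+(\dot GG^{-1})^*=2\xi+O\bigl(|x_t||\dot x_t|r^{-2}+\eps^4r^{-4}\bigr).\]
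By \eqref{eq:gauge}, \(\xi=-\zeta(x_t)-(K_{h_0}-c)\) on \(\cE_0\). The main terms of \(\Err(k)\) therefore cancel, and
\[\int_{r\ge2\rho}|\Err(k)|\lesssim\int_{r\ge2\rho}\bigl(\eps^3r^{-5}+|x_t||\dot x_t|r^{-2}\bigr)\lesssim\frac{\eps^3}{\rho}+|x_t||\dot x_t|.\]

\emph{The region \(r\le\rho\).} The metric \(k^{\rm in}\) is induced, on a fixed subquotient, by the metric \(g_t^*g_t\) on the middle term of the monad. Passing to subquotients preserves inequalities between metrics. As \(\xi\) is bounded, so is \((k^{\rm in})^{-1}\partial_tk^{\rm in}\). From \(\omega=\omega_0+O(r^2)\) and \eqref{eq:instanton},
\begin{equation}\label{eq:inner}
|K_{k^{\rm in}}|\le Cr^2|F_{k^{\rm in}}|.
\end{equation}
By Cauchy-Schwarz and the \(L^2\)-identity in \eqref{eq:instanton},
\[\int_{r\le2\rho}|K_{k^{\rm in}}|\lesssim\rho^2\cdot\rho^2\,\|F_{k^{\rm in}}\|_{L^2}\lesssim\rho^4.\]
So the integral of \(|\Err(k)|\) over \(\{r\le\rho\}\) is \(O(\rho^4)\).

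\emph{The region \(\rho\le r\le2\rho\).} Apply \(g_t\), and use the holomorphic frames of the \(\cF_i\). The Dolbeault operator becomes \(\db+O_*(\eps^2r^{-3})\). By Lemmas \ref{lem:far} and \ref{lem:correction}, and since \(\gamma_a(p)=0\), the two metrics become
\begin{align*}
k^{\rm in}&=1-\nu_p(x_t)r^{-2}+O_*(\eps^3r^{-3}),\\
k^{\rm out}&=1-\nu_p(x_t)r^{-2}+O_*(r^2+\eps r+\eps^2r^{-1}+\eps^4r^{-4}).
\end{align*}
As \(\rho=\eps^{3/4}\), both remainders are \(O_*(\eps^3\rho^{-3})\). So \(k-k^{\rm in}=O_*(\eps^3\rho^{-3})\), and
\[K_k=K_{k^{\rm in}}+O(\eps^3\rho^{-5}).\]
The estimates above for the time derivatives of \(k^{\rm in}\) and \(k^{\rm out}\) remain valid here, and \(\partial_t\chi(r/\rho)=O(t^{-1})\). So \(k^{-1}\dot k\) is bounded, and this region contributes \(O(\rho^4+\eps^3/\rho)\).

Since \(\rho^4=t^{-3/2}\) and \(\eps^3/\rho=t^{-9/8}\), we obtain (i).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

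We apply \eqref{eq:sigma} fibrewise, and write \(\Delta=-\nabla^*\nabla\) on functions. The following is a variant of Donaldson's inequality for \(\tr(h^{-1}k)+\tr(k^{-1}h)\) \cite{Don85}. Its advantage here is that the coefficients on the right are bounded.

\begin{lemma}\label{lem:subharmonic}
For families of metrics \(h,k\) on \(\cE\), the function \(\sigma=\sigma(h,k)\) satisfies
\[-\Delta\sigma\le C(|K_h|_h+|K_k|_k),\qquad (\partial_t-\Delta)\sigma\le C(|\Err(h)|_h+|\Err(k)|_k),\]
where \(C\) depends only on the rank.
\end{lemma}

\begin{proof}
The metric \(h+k\) is induced from \(h\oplus k\) by the diagonal embedding \(\cE\to\cE\oplus\cE\). Curvature decreases in holomorphic subbundles, so
\[\tr K_{h+k}\le\tr\bigl((h+k)^{-1}(hK_h+kK_k)\bigr).\]
In a holomorphic frame, \(\tr K_h=-\frac12\Delta\log\det h\). Hence \(-\Delta\sigma\le2\tr\tau(K_h-K_k)\). This gives the first inequality, and adding \eqref{eq:sigma-dot} gives the second.
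\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:normal} and \ref{prop:lattice}, the lattices \(L(\cG)\) of the Harder-Narasimhan factors are the lattices of subrepresentations of the \(V^j/V^{j-1}\). By Proposition \ref{prop:derived}, they have iterated weight filtrations. Choose any, and split the resulting filtration of \(\bigoplus V_i\) orthogonally. The coefficients of the labels define \(v_0,\dots,v_n\), and (iii) holds for this choice. Theorem \ref{thm:finite} gives \(g_t^*g_t\asymp k_0\) on \(\cE_0\). By Lemma \ref{lem:massless}, the instanton metrics \(H_p(t)\) are well defined, and \(k^{\rm in}\asymp H_p\).

Let \(k\) be as in Proposition \ref{prop:glue}. By Lemma \ref{lem:subharmonic},
\[\frac d{dt}\int_X\sigma(h,k)\lesssim t^{-9/8}+|x_t||\dot x_t|.\]
The right hand side is integrable, so \(\int_X\sigma(h,k)\) is bounded. By the maximum principle, \(|K_h|_h\) is bounded along the flow \cite{Don85}. Thus \(-\Delta\sigma(h,k)\le C\) on each compact subset of \(X\setminus Z\). The mean value inequality bounds \(\sigma(h,k)\) locally uniformly on \(X\setminus Z\), which proves (i). The growth of \(h\) determines the labelled filtration outside \(Z\), and hence the saturated subsheaves \(\ker q\). So (iii) holds for every choice of iterated weight filtrations.

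For (ii), let \(D\) be a small fixed ball around \(p\), and write \(F=F_{k^{\rm in}}\). On \(\partial D\), we have \(k^{\rm in}\asymp g_t^*g_t\asymp h\), by Lemma \ref{lem:far} and (i). Using the Dirichlet Green's function of \(D\), Lemma \ref{lem:subharmonic} and \eqref{eq:inner}, we get for \(w\in D\)
\[\sigma(h,k^{\rm in})(w)\le C+C\int_D\frac{|z|^2|F(z)|}{|z-w|^2}.\]
For \(|z|\ge C\eps\), the numerator is bounded by Lemma \ref{lem:far}, so this part of the integral is bounded.

For the remaining part, note that \(|g_t^{\pm1}|\lesssim e^{Ct}\), and that the map \(\sa\) for \(x\) is injective at every point of \(\overline D\). So \eqref{eq:instanton} gives \(\sup_D|F|\lesssim e^{At}\) for some \(A>0\). We use this bound where \(|z-w|\le e^{-At}\), and Cauchy-Schwarz elsewhere, to get
\[\int_D\frac{|F|}{|z-w|^2}\lesssim e^{-At}+\|F\|_{L^2}\Bigl(\int_{D\cap\{|z-w|\ge e^{-At}\}}|z-w|^{-4}\Bigr)^{1/2}\lesssim t^{1/2}.\]
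So \(\{|z|\le C\eps\}\) contributes \(O(\eps^2t^{1/2})=O(t^{-1/2})\). Hence \(h\asymp k^{\rm in}\asymp H_p\), uniformly on \(D\).
\end{proof}

\section{Rank two bundles}\label{sec:examples}

Finally, we compute the weight filtration in rank two, and compare it with the prediction from \(\Coh(X)/\Coh^{\ge2}(X)\).

\begin{proof}[Proof of Theorem \ref{thm:rank-two}]
The bundle \(\cE\) is semistable, so \(v_0=0\). Let \(q\colon\cE\to\cQ\) be in \(L(\cE)\). If \(\cQ\) has rank two, then \(q\) is an isomorphism. If \(\cQ\) has rank one, then \(\ker q\) is a line bundle of the same degree as \(\cL_2\). A non-zero map from it to \(\cL_2\) is an isomorphism, and so cannot factor through \(\cL_2\otimes\cI_Y\). Hence \(\ker q=\cL_1\), and \(\cL_2\otimes\cI_Y\subseteq\cQ\subseteq\cL_2\).

Thus \(L(\cE)\) is the lattice of ideals of \(\cO_Y\), with a new least element \(\mathbf 0\) and a new greatest element \(\mathbf 1\) adjoined. The mass is \(0\) on \(\mathbf 0\), is \(1\) on every ideal, and is \(2\) on \(\mathbf 1\). Given a filtration, let \(\lambda_-\) be the first index with \(a_\lambda\ne\mathbf 0\), and \(\lambda_+\) the first with \(a_\lambda=\mathbf 1\). The energy is \(\lambda_-^2+\lambda_+^2\).

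Let \(\rad b\) denote the meet of the maximal elements strictly below \(b\). An interval \([a,b]\) is complemented exactly when \(a\ge\rad b\). If \(\mathfrak m\) is the radical of \(\cO_Y\), then \(\rad^{j+1}\mathbf 1\) is the ideal \(\mathfrak m^j\) for \(0\le j\le d\), and \(\rad^{d+2}\mathbf 1=\mathbf 0\). For a paracomplemented filtration, we get
\[a_{\lambda_+-d-1}\ge\rad^{d+1}\mathbf 1\ne\mathbf 0,\]
and so \(\lambda_+-\lambda_-\ge d+1\). The radical filtration with unit steps attains equality. Hence a weight filtration has \(\lambda_\pm=\pm(d+1)/2\). Here \(\dim_+V=2\), so by Proposition \ref{prop:derived}(iv) there is no further iteration. The result follows from Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
If \(Y\) is a reduced point, Theorem \ref{thm:main}(ii) is explicit. We have \(\dim V_p=1\) and \(B_1=B_2=0\), and the real ADHM equation gives \(|I|^2=|J|^2=|JI|\asymp t^{-1}\). So the model is the charge one instanton of size comparable to \(t^{-1/2}\). Uniformly on \(X\), the restriction of \(h(t)\) to \(\cL_1\) is comparable to \(r^2/(1+tr^2)\) times a fixed smooth metric on \(\cL_1\).
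\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:counterexample}]
On \(\PP^2\), let \(Y_d\) be the subscheme given in affine coordinates by the ideal \((z_1,z_2^d)\). It is a local complete intersection, and \(H^2(\PP^2,\cO)=0\). So Serre's construction gives a vector bundle
\[0\to\cO\to\cE_d\to\cI_{Y_d}\to0.\]
Let \(\cE=\cE_4\oplus\Sym^2\cE_1\), which is semistable of degree zero. Solutions of \eqref{eq:hym} on \(\cE_4\) and \(\cE_1\) induce a solution on \(\cE\). By Lemma \ref{lem:subharmonic} and the maximum principle, all other solutions are uniformly equivalent to it. By Theorem \ref{thm:rank-two}, the exponents of \(t\) are \(-\frac52,\frac52\) on the first summand, and \(-2,0,2\) on the second. So the filtration giving the growth begins with \(\cO\subset\cE_4\).

Now work in \(\Coh(X)/\Coh^{\ge2}(X)\). There \(\cE_d\) is an extension of \(\cO\) by \(\cO\). It does not split, by Hartogs' theorem and \(h^0(\cE_d)=1\). The object \(\Sym^2\cE_1\) has three factors \(\cO\), and both consecutive extension classes are non-zero multiples of the class of \(\cE_1\). So the lattices of the two summands are chains of lengths two and three, with unit masses. Their weights are \(-\frac12,\frac12\) and \(-1,0,1\) respectively.

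The weight filtration of \(\cE\) in this category is unique \cite{HKKP23}, so it is invariant under scaling each summand. It is therefore a direct sum of filtrations, and each of these must minimise the energy. Its first step is the simple object \(\cO\subset\Sym^2\cE_1\), which iteration cannot refine. The two filtrations of \(\cE\) thus have different first steps.

In higher dimensions, pull back to \(\PP^2\times\PP^l\) with a product metric. Solutions of the flow pull back to solutions, and the computation of the lattices is unchanged.
\end{proof}

\begin{thebibliography}{HKKP26}

\bibitem[ADHM78]{ADHM78} M. Atiyah, V. Drinfeld, N. Hitchin and Yu. Manin, \emph{Construction of instantons}, Phys. Lett. A 65 (1978).

\bibitem[BPPW22]{BPPW22} N. Broomhead, D. Pauksztello, D. Ploog and J. Woolf, \emph{Partial compactification of stability manifolds by massless semistable objects}, arXiv:2208.03173.

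\bibitem[Buc95]{Buc95} N. Buchdahl, \emph{Sequences of stable bundles over a compact complex surface}, arXiv:alg-geom/9505005.

\bibitem[DW04]{DW04} G. Daskalopoulos and R. Wentworth, \emph{Convergence properties of the Yang-Mills flow on K\"ahler surfaces}, J. Reine Angew. Math. 575 (2004).

\bibitem[DW07]{DW07} G. Daskalopoulos and R. Wentworth, \emph{On the blow-up set of the Yang-Mills flow on K\"ahler surfaces}, Math. Z. 256 (2007).

\bibitem[Don84]{Don84} S. Donaldson, \emph{Instantons and geometric invariant theory}, Comm. Math. Phys. 93 (1984).

\bibitem[Don85]{Don85} S. Donaldson, \emph{Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).

\bibitem[DK90]{DK90} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[GM88]{GM88} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

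\bibitem[HKKP18]{HKKP18} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Iterated logarithms and gradient flows}, arXiv:1802.04123.

\bibitem[HKKP23]{HKKP23} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. 123 (2023), arXiv:1706.01073.

\bibitem[HKKP26]{HKKP26} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.

\bibitem[Jac16]{Jac16} A. Jacob, \emph{The Yang-Mills flow and the Atiyah-Bott formula on compact K\"ahler manifolds}, Amer. J. Math. 138 (2016).

\bibitem[Kin94]{Kin94} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem[Lam26a]{Lam26a} S. T. Lam, \emph{Semistability and asymptotics of geometric flows}, arXiv:2606.09235.

\bibitem[Lam26b]{Lam26b} S. T. Lam, \emph{Complete asymptotics of the K\"ahler-Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.

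\bibitem[Sib15]{Sib15} B. Sibley, \emph{Asymptotics of the Yang-Mills flow for holomorphic vector bundles over K\"ahler manifolds: the canonical structure of the limit}, J. Reine Angew. Math. 706 (2015).

\bibitem[SW15]{SW15} B. Sibley and R. Wentworth, \emph{Analytic cycles, Bott-Chern forms, and singular sets for the Yang-Mills flow on K\"ahler manifolds}, Adv. Math. 279 (2015).

\bibitem[SWZ22]{SWZ22} Y. Sire, J. Wei and Y. Zheng, \emph{Infinite time bubbling for the \(SU(2)\) Yang-Mills heat flow on \(\R^4\)}, arXiv:2208.13875.

\bibitem[Taj20]{Taj20} T. Tajakka, \emph{Uhlenbeck compactification as a Bridgeland moduli space}, arXiv:2007.12237.

\bibitem[Tau82]{Tau82} C. Taubes, \emph{Self-dual Yang-Mills connections on non-self-dual 4-manifolds}, J. Differential Geom. 17 (1982).

\bibitem[UY86]{UY86} K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).

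\end{thebibliography}

\end{document}
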